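\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\LM}{\mathcal{L}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\restrict}{\mathop{\llcorner}}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tan}{Tan}

\begin{document}

\title{A short proof of the sharp decay rate for the quadratic tilt-excess
of two dimensional varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
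Kolasi\'nski and Menne proved that a two dimensional integral varifold of
locally bounded first variation has tilt integral $o(r^4\log(1/r))$ on balls
of radius $r$ about almost every point. We derive this theorem from the
Sobolev inequality and classical facts on convex functions. Multivalued
approximation and Orlicz spaces are not needed. The second order
rectifiability theorem, on which the original proof is built, is not assumed:
it receives a short proof by optimal transport. Integrality may be replaced by
a lower bound on the density.
\end{abstract}

\paragraph{Keywords.} Rectifiable varifold, first variation, quadratic
tilt-excess, second order rectifiability, truncation, optimal transport.

\section*{Introduction}

\subsection*{Overview}

The quadratic tilt-excess measures the mean square oscillation of the tangent
plane of a varifold in a ball. For two dimensional integral varifolds of
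locally bounded first variation, its exact rate of decay almost everywhere was
found by Kolasi\'nski and Menne \cite[Theorem~A]{KM}. The purpose of this
article is to give a short proof of their theorem which depends neither on
their lemmas nor on any earlier result on tilt decay or second order
rectifiability of varifolds.

\subsection*{Known results}

Let $V$ be a two dimensional integral varifold such that $\|\delta V\|$ is a
Radon measure. Denote by $\tau(z)$ the orthogonal projection onto its tangent
plane at $z$, and consider, at $\|V\|$ almost all $c$, the quantity
\[
  \textstyle\int_{\B(c,r)}|\tau(z)-\tau(c)|^2\ud\|V\|z .
\]
Brakke \cite[5.7]{Brakke} showed that it is $o(r^3)$, and Menne
\cite{MenneDecay,MenneC2} that it is $o(r^{4-\varepsilon})$ for every
$\varepsilon>0$. The rate $o(r^4\log(1/r))$ and its optimality are Theorems~A
and~B of \cite{KM}.

The proof of the rate in \cite{KM} starts from Menne's theorem
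\cite[Theorem~1]{MenneC2} that integral varifolds of locally bounded first
variation are almost covered by countably many submanifolds of class~$2$. That
theorem in turn relies on Brakke's decay, on approximation by $Q$ valued
functions, and on $\mathbf{L}_p$ theory for elliptic systems. Four further
tools are then developed in \cite[\S\S\,4, 6--8]{KM}: a differentiation theorem
which improves $O$ to $o$, a coercive estimate in an Orlicz space, an auxiliary
function obtained from a $Q$ valued approximation, and embedding theorems for
that function.

Recently, Santilli \cite[4.1, 4.2]{Santilli} used truncation and the Sobolev
inequality to estimate the \emph{first} power of the tilt relative to a given
submanifold of class~$2$. He and Tsiamis \cite{Tsiamis} also applied optimal
transport to varifolds in order to prove sharp isoperimetric inequalities. In
both papers second order rectifiability is assumed or taken from
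\cite{MenneC2}. These are the works closest in method to the present one, see
\ref{rem:transport}, \ref{rem:truncation}, and \ref{rem:iteration}.

\subsection*{Results of the present article}

\begin{introtheorem}[see \ref{thm:decay}]\label{intro:decay}
Suppose $n>2$, $U$ is an open subset of $\R^n$, $V$ is a two dimensional
rectifiable varifold in $U$ whose density is at least $1$ at $\|V\|$ almost all
points, and $\|\delta V\|$ is a Radon measure.

Then, for $\|V\|$ almost all $c$,
\[
  \lim_{r\to0+}r^{-4}(\log(1/r))^{-1}
  \textstyle\int_{\B(c,r)}|\tau(z)-\tau(c)|^2\ud\|V\|z=0 .
\]
\end{introtheorem}

For integral $V$ this is \cite[Theorem~A]{KM}. The extension to real densities
answers the question in \cite[9.4]{KM}. The required rectifiability is obtained
in every dimension and without any hypothesis on the density.

\begin{introtheorem}[see \ref{thm:c2}]\label{intro:c2}
Suppose $0<m<n$, $V$ is an $m$ dimensional rectifiable varifold in an open
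subset $U$ of $\R^n$, and $\|\delta V\|$ is a Radon measure.

Then countably many $m$ dimensional submanifolds of class $2$ cover $\|V\|$
almost all of $U$.
\end{introtheorem}

We also include a brief verification that the rate is optimal, see
\ref{ex:sharp}. Theorems~C and~D of \cite{KM} concern different questions and
are not discussed.

\subsection*{Outline of the proofs}

\subsubsection*{Theorem \ref{intro:decay}}
Let $g$ be a function of class $2$ vanishing on one of the covering
submanifolds, and let $f$ be $g$ cut off to $\B(c,r)$. Let $\alpha$ bound the
mass of the Laplacian of $f$ on $V$, and the first variation, over the set
where $f\neq0$. Slice $f$ into layers of height comparable to $\alpha$. Each
layer carries energy of order $\alpha^2$, and the measure of the superlevel
sets decreases geometrically until it is of order $\alpha^2$. Summing over the
layers bounds both $\int|\nabla f|$ and $\int|\nabla f|^2$. As $g$ vanishes on
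most of the ball, the first bound yields $\alpha=o(r^2)$. The second bound then
yields the theorem; the logarithm counts the layers.

\subsubsection*{Theorem \ref{intro:c2}}
Transport Lebesgue measure onto a piece of $\|V\|$ by the gradient of a convex
function $v$, and let $u$ be the conjugate of $v$. By monotonicity, $u$ stays
within $O(r^2)$ of its supporting affine functions on a definite portion of the
varifold in $\B(c,r)$. This forces the Hessian of $v$ to have rank at least
$m$. By the coarea formula, $u$ then has subdifferentials of dimension at least
$n-m$ almost everywhere on that piece. The set of such points is second order
rectifiable for every convex function.

\subsection*{Organisation of the paper}

Section~\ref{sec:notation} lists the results used without proof.
Section~\ref{sec:c2} contains Theorem~\ref{intro:c2},
Sections~\ref{sec:coercive} and~\ref{sec:decay} contain
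Theorem~\ref{intro:decay}, and Section~\ref{sec:example} contains the example.
A reader who grants Menne's theorem, as is done in \cite{KM}, and who is
concerned with integral varifolds only may omit \ref{mini:convex} and
Section~\ref{sec:c2}.

\section{Notation}\label{sec:notation}

For varifolds we refer to \cite{Allard,Simon}. Closed balls are denoted by
$\B(c,r)$, the gradient and Hessian of $f$ by $Df$ and $D^2f$, and the
subdifferential of a convex function $u$ at $c$ by $\partial u(c)$. Linear maps
carry the Hilbert--Schmidt norm. The letter $\Gamma$ stands for positive finite
numbers which may change from line to line but do not depend on the radius
under consideration.

\begin{miniremark}\label{mini:setting}
Suppose $0<m<n$ are integers, $U$ is an open subset of $\R^n$, $V$ is an $m$
dimensional rectifiable varifold in $U$, and $\|\delta V\|$ is a Radon measure.
Abbreviate $\mu=\|V\|$ and $\sigma=\|\delta V\|$. The density $\Theta(z)$ of
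$\mu$ and the projection $\tau(z)$ onto the approximate tangent plane exist for
$\mu$ almost all $z$. Let
\[
  \nabla f(z)=\tau(z)Df(z),\qquad Lf(z)=\trace\big(\tau(z)\circ D^2f(z)\big).
\]
If $\theta$ is of class $1$, $f$ is of class $2$, and one of them has compact
support in $U$, then evaluating $\delta V$ on $\theta\,Df$ gives
\begin{equation}\label{eq:variation}
  \Big|\int(\nabla\theta\cdot\nabla f+\theta\,Lf)\ud\mu\Big|
  \le\int|\theta|\,|Df|\ud\sigma .
\end{equation}
\end{miniremark}

\begin{miniremark}\label{mini:basic}
In the situation of \ref{mini:setting} the following hold, see
\cite[3.5]{Allard}, \cite[\S\S\,11, 12, 15]{Simon}, and \cite[2.9]{Federer}.
\begin{enumerate}
\item\label{it:blowup} For $\mu$ almost all $c$, we have $0<\Theta(c)<\infty$
and, for every continuous $k$ with compact support,
\[
  \lim_{r\to0+}r^{-m}\textstyle\int k((z-c)/r)\ud\mu z
  =\Theta(c)\int_{\im\tau(c)}k\ud\HM^m .
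\]
\item\label{it:locality} If $M$ is an $m$ dimensional submanifold of class
$1$, then $\im\tau(c)=\Tan(M,c)$ for $\mu$ almost all $c\in M$. If $f$ is of
class $1$ and $t\in\R$, then $\nabla f=0$ at $\mu$ almost all points of
$\{f=t\}$.
\item\label{it:density} If $\nu$ is a Radon measure over $U$, then
$\lim_{r\to0+}r^{-m}\nu(\B(c,r))$ exists and is finite for $\mu$ almost all
$c$. It vanishes at $\mu$ almost all points of any Borel set of $\nu$ measure
zero.
\end{enumerate}
\end{miniremark}

\begin{miniremark}[Sobolev inequality]\label{mini:sobolev}
Suppose in addition that $m=2$ and $\Theta\ge1$ at $\mu$ almost all points.
Then, for $\theta$ of class $1$ with compact support in $U$,
\begin{equation}\label{eq:sobolev}
  \Big(\int\theta^2\ud\mu\Big)^{1/2}
  \le\gamma\Big(\int|\nabla\theta|\ud\mu+\int|\theta|\ud\sigma\Big),
\end{equation}
where $1\le\gamma<\infty$ depends at most on $n$. This is due to Allard
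\cite[\S\,7]{Allard} and Michael and Simon \cite{MS}; see also
\cite[10.1\,(2a)]{MenneWeak}.
\end{miniremark}

\begin{miniremark}\label{mini:convex}
Let $B$ be the open unit ball of $\R^n$ and $0<m<n$. Section~\ref{sec:c2} uses
four classical theorems, none of which involves varifolds.
\begin{enumerate}
\item\label{it:brenier} (Brenier \cite{Brenier}, McCann \cite{McCann}.) If
$\nu$ is a nonzero Radon measure over $\R^n$ with compact support, then there
is a convex $v:B\to\R$ such that the image of $\LM^n\restrict B$ under $Dv$ is
a positive multiple of $\nu$.
\item\label{it:alexandrov} (Alexandrov, see \cite[Theorem~14.25]{Villani}.) If
$v:B\to\R$ is convex, then for $\LM^n$ almost all $q\in B$ there is a symmetric
matrix $H(q)$ with
\[
  v(q+\xi)=v(q)+Dv(q)\cdot\xi+\tfrac12H(q)\xi\cdot\xi+o(|\xi|^2)
  \quad\text{as $\xi\to0$},
\]
and $Dv$ is differentiable at $q$ relative to its domain, with differential
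$H(q)$.
\item\label{it:alberti} (Alberti \cite{Alberti}.) If $u:\R^n\to\R$ is convex,
then countably many $m$ dimensional submanifolds of class $2$ cover $\HM^m$
almost all of the set $\{z:\dim\partial u(z)\ge n-m\}$.
\item\label{it:coarea} (Coarea formula, see \cite[3.1.8, 3.2.22]{Federer}.)
Suppose $P$ is a Borel set of full measure in $B$, $Z$ is a compact subset of
an $m$ dimensional submanifold of class $1$, and $F:P\to Z$ has differential
$H(q)$ relative to $P$ at each $q\in P$. Then, for Borel sets $N\subset Z$,
\[
  \textstyle\int_{F^{-1}[N]}\|\bigwedge_mH\|\ud\LM^n
  =\int_N\HM^{n-m}(F^{-1}[\{z\}])\ud\HM^mz .
\]
\end{enumerate}
\end{miniremark}

\section{Second order rectifiability}\label{sec:c2}

In this section Theorem~\ref{intro:c2} is proven. The first variation enters
only through the following lemma, which expresses that convex functions grow at
most quadratically along the varifold.

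\begin{lemma}\label{lem:growth}
Suppose $V$ is as in \ref{mini:setting} and $u:\R^n\to\R$ is convex with
$\Lip u\le1$.

Then for $\mu$ almost all $c$ there is $0<\Lambda<\infty$ such that
\[
  \liminf_{r\to0+}r^{-m}\int_{\B(c,r)}\exp\big(-h/(\Lambda r^2)\big)\ud\mu>0
\]
whenever $q\in\partial u(c)$ and $h(z)=u(z)-u(c)-q\cdot(z-c)$.
\end{lemma}

\begin{proof}
Convolution with even nonnegative kernels gives smooth convex functions
$u_i\ge u$ with $|Du_i|\le1$ converging uniformly to $u$. We have $Lu_i\ge0$
and, by \eqref{eq:variation},
\[
  \textstyle\int\theta\,Lu_i\ud\mu\le\int\theta\ud\sigma+\int|D\theta|\ud\mu
\]
for nonnegative test functions $\theta$. Passing to a subsequence, the measures
$(Lu_i)\mu$ therefore converge weakly to a Radon measure $\lambda$ over $U$. By
\ref{mini:basic}, $\mu$ almost all $c$ satisfy
\ref{mini:basic}\,(\ref{it:blowup}) and admit $0<K<\infty$ and $r_0>0$ with
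\[
  \B(c,r_0)\subset U,\qquad
  (\lambda+\sigma)(\B(c,s))\le Ks^m\quad\text{for $0<s\le r_0$}.
\]
Fix such a point and assume $c=0$.

Suppose $q\in\partial u(0)$ and $t>0$. Let $w=\exp(-h/t)$, and define $w_i$
likewise with $u_i(z)-u(0)-q\cdot z$ in place of $h(z)$. Then $w_i\to w$
uniformly and
\[
  0<w_i\le1,\qquad |Dw_i|\le2/t,\qquad Lw_i\ge-Lu_i/t .
\]
For $0<s\le r_0$ let $\phi_s(z)=\sup\{1-|z|^2/s^2,0\}$. The function $\phi_s^3$
is of class $2$ and $|D(\phi_s^3)|\le6/s$. Apply \eqref{eq:variation} with
$(\theta,f)$ equal to $(w_i,\phi_s^3)$ and to $(\phi_s^3,w_i)$, and subtract:
\[
  \int w_i\,L(\phi_s^3)\ud\mu
  \ge-\frac1t\int\phi_s^3\,Lu_i\ud\mu
     -\Big(\frac6s+\frac2t\Big)\sigma(\B(0,s)).
\]
Letting $i\to\infty$, we obtain $\int w\,L(\phi_s^3)\ud\mu\ge-Ks^m(6/s+2/t)$.
On the other hand, since $|\tau(z)z|\le|z|$,
\[
  L(\phi_s^3)=-6ms^{-2}\phi_s^2+24s^{-4}\phi_s|\tau(z)z|^2
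  \le6s^{m-1}\,\partial_s(s^{-m}\phi_s^2).
\]
Hence $I(s)=s^{-m}\int\phi_s^2w\ud\mu$ satisfies $I'(s)\ge-K(1+s/(3t))$. As $w$
is continuous and $w(0)=1$, the limit of $I(s)$ as $s\to0+$ equals
$\kappa=\Theta(0)\int_{\im\tau(0)}\phi_1^2\ud\HM^m>0$. Consequently,
\[
  r^{-m}\textstyle\int_{\B(0,r)}\exp(-h/t)\ud\mu\ge I(r)\ge\kappa-Kr-Kr^2/(6t)
\]
for all $0<r\le r_0$ and $t>0$. With $\Lambda=K/(3\kappa)$ and $t=\Lambda r^2$,
the right hand side equals $\kappa/2-Kr$.
\end{proof}

\begin{theorem}\label{thm:c2}
Suppose $V$ is as in \ref{mini:setting}.

Then countably many $m$ dimensional submanifolds of $\R^n$ of class $2$ cover
$\mu$ almost all of $U$.
\end{theorem}

\begin{proof}
Since $V$ is rectifiable, it suffices to cover $\mu$ almost all of a compact
set $Z\subset U$ with $\mu(Z)>0$ which lies in an $m$ dimensional submanifold
of class~$1$. Take $v:B\to\R$ from \ref{mini:convex}\,(\ref{it:brenier}) with
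$\nu=\mu\restrict Z$. As $v$ is bounded from below,
\[
  u(z)=\sup\{q\cdot z-v(q):q\in B\}
\]
defines a convex function on $\R^n$ with $\Lip u\le1$. If $c=Dv(q)$, then the
supremum defining $u(c)$ is attained at $q$, so that
\begin{equation}\label{eq:contact}
  u(c)=q\cdot c-v(q),\qquad q\in\partial u(c).
\end{equation}
Preimages of $\mu$ null sets under $Dv$ are $\LM^n$ null. Thus there is a Borel
set $P$ of full measure in $B$ such that each $q\in P$ satisfies
\ref{mini:convex}\,(\ref{it:alexandrov}), and $c=Dv(q)$ belongs to $Z$ and
satisfies \ref{mini:basic}\,(\ref{it:blowup}) and the conclusion of
\ref{lem:growth}.

First, we show that \emph{$H(q)$ has rank at least $m$ for $q\in P$}. Let
$c=Dv(q)$ and $T=\im\tau(c)$, and take $h$ and $\Lambda$ as in
\ref{lem:growth}. Whenever $q+\xi\in B$, the definition of $u$ and
\eqref{eq:contact} give
\[
  h(z)=u(z)+v(q)-q\cdot z
  \ge\xi\cdot(z-c)-\big(v(q+\xi)-v(q)-\xi\cdot c\big).
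\]
Suppose $H(q)e=0$ and $j$ is a positive integer. For $\xi=\pm jre$ the last
bracket is $o(r^2)$ as $r\to0+$. Hence $r^{-2}h(c+ry)\ge j|e\cdot y|-o(1)$
uniformly in $y$, and \ref{mini:basic}\,(\ref{it:blowup}) implies
\[
  \limsup_{r\to0+}r^{-m}\int_{\B(c,r)}\exp\Big(-\frac h{\Lambda r^2}\Big)\ud\mu
  \le\Theta(c)\int_{T\cap\B(0,1)}
     \exp\Big(-\frac{j|e\cdot y|}\Lambda\Big)\ud\HM^my .
\]
The left hand side is positive by \ref{lem:growth}. The right hand side tends
to $0$ as $j\to\infty$ unless $e\in T^\perp$. Therefore
$\ker H(q)\subset T^\perp$, as required.

Next, let $N$ be the part of $Z$ outside the submanifolds associated with $u$
in \ref{mini:convex}\,(\ref{it:alberti}), and let $F=Dv|P$. For $\HM^m$ almost
all $z\in N$, the set $\partial u(z)$ has dimension less than $n-m$, and it
contains $F^{-1}[\{z\}]$ by \eqref{eq:contact}. So
\ref{mini:convex}\,(\ref{it:coarea}) yields
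\[
  \textstyle\int_{F^{-1}[N]}\|\bigwedge_mH\|\ud\LM^n=0 .
\]
The integrand is positive by the preceding paragraph. Hence
$\LM^n(F^{-1}[N])=0$, that is, $\mu(N)=0$.
\end{proof}

\begin{remark}
For integral varifolds, \ref{thm:c2} is the first half of Menne
\cite[Theorem~1]{MenneC2}. The second half, locality of the mean curvature, is
neither needed nor reproved here. The case of bounded mean curvature and real
densities bounded from below is due to Santilli \cite{SantilliC2}.
\end{remark}

\begin{remark}\label{rem:transport}
Optimal transport was applied to smooth submanifolds by Castillon
\cite{Castillon} and by Brendle and Eichmair \cite{BE}; the transport problem
above is of the type used in \cite{BE}. Its use on varifolds, and the fact that
the tangential Laplacian of a convex function is a measure, occur in Santilli
\cite{Santilli} and Tsiamis \cite{Tsiamis}; the latter also tests with
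functions of $h/r^2$. There the second order structure serves to analyse the
transport map, whereas here it is deduced from that map. The differential
inequality for $I$ is the usual monotonicity argument, see
\cite[\S\,17]{Simon}.
\end{remark}

\section{A coercive estimate}\label{sec:coercive}

Here the gradient of a compactly supported function on a two dimensional
varifold is estimated in terms of the mass of its Laplacian. This one lemma
takes the place of \cite[\S\S\,6--8]{KM}.

\begin{lemma}\label{lem:layers}
Suppose $V$ and $\gamma$ are as in \ref{mini:sobolev}, $f:U\to\R$ is of class
$2$ with compact support, $|Df|\le1$, $0<\alpha<\infty$, and
\[
  A=\{f\neq0\},\qquad a=\mu(A)^{1/2},\qquad
  \sigma(A)+\textstyle\int_A|Lf|\ud\mu\le\alpha .
\]

Then
\[
  \int|\nabla f|\ud\mu\le15\gamma\alpha a,\qquad
  \int|\nabla f|^2\ud\mu\le17\gamma^2\alpha^2\log_2(2+a/\alpha).
\]
\end{lemma}

\begin{proof}
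Let $k=4\gamma^2\alpha$ and, for $j=0,1,2,\dots$,
\[
  A_j=\{|f|>jk\},\qquad a_j=\mu(A_j)^{1/2},\qquad E_j=\{jk<|f|<(j+1)k\}.
\]
Define $\theta_j(z)=\int_0^{f(z)}\chi_j$, where $\chi_j$ is the characteristic
function of the open set $\{s:jk<|s|<(j+1)k\}$. Approximating $\chi_j$ from
below by continuous functions shows that \eqref{eq:variation} and
\eqref{eq:sobolev} hold for $\theta=\theta_j$, with $\nabla\theta_j$ equal to
$\nabla f$ on $E_j$ and to $0$ elsewhere. Notice that $\theta_j$ vanishes
outside $A$ and that $|\theta_j|\le k$, with equality on $A_{j+1}$. From
\eqref{eq:variation} and H\"older's inequality we get
\begin{equation}\label{eq:layer}
  \int_{E_j}|\nabla f|^2\ud\mu\le k\alpha=4\gamma^2\alpha^2,\qquad
  \int_{E_j}|\nabla f|\ud\mu\le2\gamma\alpha a_j .
\end{equation}
Then \eqref{eq:sobolev} gives $ka_{j+1}\le\gamma(2\gamma\alpha a_j+k\alpha)$,
that is, $a_{j+1}\le a_j/2+\gamma\alpha$. Therefore
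\[
  a_j\le2^{-j}a+2\gamma\alpha\quad\text{for all $j$}.
\]
Let $J$ be the least nonnegative integer with $2^{-J}a\le\gamma\alpha$. Then
\[
  a_j\le3\cdot2^{-j}a\quad\text{for $j<J$},\qquad
  a_J\le\inf\{a,3\gamma\alpha\},\qquad J\le1+\log_2(2+a/\alpha).
\]
By \ref{mini:basic}\,(\ref{it:locality}), $\nabla f$ vanishes almost everywhere
outside $E_0\cup\dots\cup E_{J-1}\cup A_J$. Using \eqref{eq:layer} on the
layers and $|\nabla f|\le1$ on $A_J$, we conclude
\begin{gather*}
  \textstyle\int|\nabla f|\ud\mu\le2\gamma\alpha\sum_{j<J}a_j+a_J^2
  \le12\gamma\alpha a+3\gamma\alpha a,\\
  \textstyle\int|\nabla f|^2\ud\mu\le4\gamma^2\alpha^2J+a_J^2
  \le(4J+9)\gamma^2\alpha^2 .\qedhere
\end{gather*}
\end{proof}

\begin{remark}\label{rem:truncation}
Estimating layer by layer is a standard device for elliptic equations with
measure data, see Boccardo and Gallou\"et \cite{BG}. The geometric decay of
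$a_j$ corresponds to the exponential integrability of Brezis and Merle
\cite{BM}. A version of the first inequality, valid in every dimension $m\ge2$,
is Santilli's \cite[4.1]{Santilli}. The second inequality is what produces the
sharp rate.
\end{remark}

\section{Quadratic tilt-excess, decay rates}\label{sec:decay}

We now localise \ref{lem:layers} at the zeros of a function of class $2$ and
deduce Theorem~\ref{intro:decay}.

\begin{lemma}\label{lem:zeros}
Suppose $V$ is as in \ref{mini:sobolev} and $g:U\to\R$ is of class $2$.

Then, for $\mu$ almost all $c$ with $g(c)=0$,
\[
  \lim_{r\to0+}r^{-4}(\log(1/r))^{-1}
  \textstyle\int_{\B(c,r)}|\nabla g|^2\ud\mu=0 .
\]
\end{lemma}

\begin{proof}
Let $\nu=(\mu+\sigma)\restrict\{g\ne0\}$. By
\ref{mini:basic}\,(\ref{it:density}), $\mu$ almost all $c$ with $g(c)=0$
satisfy
\[
  \varepsilon(r)=r+r^{-1}\nu(\B(c,r))^{1/2}\to0\quad\text{as $r\to0+$}.
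\]
Fix such $c$, choose $r_0>0$ with $\B(c,r_0)\subset U$ and $\varepsilon(r)\le1$
for $0<r\le r_0$, and consider only these $r$. Define
\[
  \beta(r)=\textstyle\int_{\B(c,r)}\big(r^{-3}|\nabla g|+r^{-4}|g|\big)\ud\mu .
\]

Choose a smooth function $\phi$ which is supported in $\B(0,1)$ and equals $1$
on $\B(0,1/2)$, and let $f_r(z)=\phi((z-c)/r)g(z)$. Since $|g|\le\Gamma r$ on
$\B(c,r)$, we have
\[
  |f_r|\le\Gamma r,\qquad|Df_r|\le\Gamma,\qquad
  |Lf_r|\le\Gamma\big(1+r^{-1}|\nabla g|+r^{-2}|g|\big).
\]
Multiplying $g$ by a positive number, we may assume $|Df_r|\le1$ for all $r$.
The set $A=\{f_r\ne0\}$ is contained in $\B(c,r)\cap\{g\ne0\}$, so
$(\mu+\sigma)(A)\le\varepsilon(r)^2r^2$. Thus \ref{lem:layers} applies to $f_r$
with
\[
  a\le\varepsilon(r)r,\qquad
  \alpha=\alpha(r)=\Delta r^2\big(\varepsilon(r)^2+\beta(r)\big),
\]
where $1\le\Delta<\infty$ is independent of $r$. Its first inequality, followed
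by H\"older's inequality and \eqref{eq:sobolev}, gives
\begin{gather*}
  \textstyle\int|\nabla f_r|\ud\mu\le\Gamma\varepsilon(r)r\alpha(r),\\
  \textstyle\int|f_r|\ud\mu
  \le a\gamma\big(\int|\nabla f_r|\ud\mu+\Gamma r\sigma(A)\big)
  \le\Gamma\varepsilon(r)r^2\alpha(r).
\end{gather*}
As $f_r=g$ on $\B(c,r/2)$, it follows that
\begin{equation}\label{eq:iteration}
  \beta(r/2)\le\Gamma\varepsilon(r)\big(1+\beta(r)\big).
\end{equation}

Choose $0<r_1\le r_0$ such that the factor $\Gamma\varepsilon(r)$ in
\eqref{eq:iteration} is at most $1/2$ for $r\le r_1$. Any bound $b\ge1$ for
$\beta$ on $[r_1/2,r_1]$ then extends to $(0,r_1]$ by induction. Using
\eqref{eq:iteration} once more, we find $\beta(r)\to0$, hence
$\alpha(r)=o(r^2)$ as $r\to0+$. Finally, $a\le r$ and $\alpha(r)\ge r^4$, so
the second inequality of \ref{lem:layers} yields
\[
  \textstyle\int_{\B(c,r/2)}|\nabla g|^2\ud\mu
  \le17\gamma^2\alpha(r)^2\log_2(2+r^{-3})=o\big(r^4\log(1/r)\big).\qedhere
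\]
\end{proof}

\begin{remark}\label{rem:iteration}
The argument leading to $\beta(r)\to0$ is that of Santilli
\cite[4.2]{Santilli}, who carries it out for the distance from a submanifold.
The idea of deriving tilt decay from second order rectifiability goes back to
Sch\"atzle, see \cite[Theorem~3.1]{Schaetzle}, and also underlies \cite{KM}.
\end{remark}

\begin{theorem}\label{thm:decay}
Suppose $V$ is as in \ref{mini:setting}, $m=2$, and $\Theta\ge1$ at $\mu$
almost all points.

Then, for $\mu$ almost all $c$,
\[
  \lim_{r\to0+}r^{-4}(\log(1/r))^{-1}
  \textstyle\int_{\B(c,r)}|\tau(z)-\tau(c)|^2\ud\mu z=0 .
\]
\end{theorem}

\begin{proof}
The assertion is local. By \ref{thm:c2} it therefore suffices to prove it at
$\mu$ almost all points of
\[
  M=\{g_1=\dots=g_{n-2}=0\},
\]
where $g_i:U\to\R$ are of class $2$ and have linearly independent gradients.
For $\mu$ almost all $c\in M$, the conclusion of \ref{lem:zeros} holds for each
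$g_i$, and the vectors $Dg_i(c)$ form a basis of $\ker\tau(c)$ by
\ref{mini:basic}\,(\ref{it:locality}). Orthogonal projections $S$ and $T$ of
equal rank satisfy $|S-T|^2=2|S\circ(1-T)|^2$. Hence, for $\mu$ almost all $z$
near $c$,
\[
  |\tau(z)-\tau(c)|^2\le\Gamma\sum_{i=1}^{n-2}|\tau(z)Dg_i(c)|^2
  \le\Gamma\Big(|z-c|^2+\sum_{i=1}^{n-2}|\nabla g_i(z)|^2\Big).
\]
Integrating over $\B(c,r)$, the first term contributes $O(r^4)$ and the others
contribute $o(r^4\log(1/r))$.
\end{proof}

\section{Quadratic tilt-excess, an example}\label{sec:example}

For completeness we verify that \ref{thm:decay} cannot be improved, which is
\cite[Theorem~B]{KM}. The plan of placing small bumps in the holes of a Cantor
set is taken from \cite[\S\,5]{KM}. An explicit logarithm replaces the surface
glued there from a sphere and a catenoid.

\begin{example}\label{ex:sharp}
Suppose $\omega:(0,1]\to(0,1]$ satisfies $\omega(r)\to0$ as $r\to0+$.

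Then there is a Lipschitzian $f:\R^2\to\R$ whose graph, taken with multiplicity
one, defines a varifold $V$ such that $\|\delta V\|(\R^3)<\infty$ and
\[
  \limsup_{r\to0+}\omega(r)^{-1}r^{-4}(\log(1/r))^{-1}
  \textstyle\int_{\B(c,r)}|\tau(z)-\tau(c)|^2\ud\|V\|z>0
\]
for all $c$ in a set of positive $\|V\|$ measure.
\end{example}

\begin{proof}[Construction]
Choose a smooth $\phi:\R^2\to\R$ which is supported in $\B(0,1)$ and equals $1$
on $\B(0,1/2)$. For $0<t\le1/4$ define
\[
  b_t(x)=t^2\phi(x/t)\log(t^{-2}|x|^2+t^2).
\]
With $\Gamma$ independent of $t$, we have $|Db_t|\le\Gamma t^2(|x|+t^2)^{-1}$
and $|D^2b_t|\le\Gamma t^2(|x|+t^2)^{-2}$. On $\B(0,t/2)$, moreover,
$Db_t=2t^2x(|x|^2+t^4)^{-1}$ and $\trace D^2b_t=4t^6(|x|^2+t^4)^{-2}$. Hence
\begin{equation}\label{eq:bump}
\begin{gathered}
  \textstyle\int\big(|\trace D^2b_t|+|Db_t|^2|D^2b_t|\big)\ud\LM^2
  \le\Gamma t^2,\\
  \textstyle\int|Db_t|^2\ud\LM^2\ge t^4\log(1/t),
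\end{gathered}
\end{equation}
and there is $0<\eta\le1$ with $\Lip(\eta b_t)\le1$ for all $t$.

Choose $r_i\le1/4$, reciprocals of positive integers, such that
\[
  \omega(2r_i)\le16^{-i},\qquad r_{i+1}\le t_i,\qquad
  \text{where $t_i=2^{-i-3}r_i$},
\]
for $i=1,2,\dots$. The discs of generation $i$ are the $\B(a,t_i)$ with
$a\in r_i\mathbf{Z}^2\cap[0,1]^2$. They are pairwise disjoint and at most
$4r_i^{-2}$ in number. Proceeding by generations, retain each disc which meets
no disc retained earlier. Let $f$ be the sum of the functions
$\eta b_{t_i}(\cdot-a)$ over the retained discs; then $\Lip f\le1$.

The mean curvature of the graph of a smooth function $g$ with $\Lip g\le1$ is
bounded by $\Gamma(|\trace D^2g|+|Dg|^2|D^2g|)$. By \eqref{eq:bump}, the graphs
of the partial sums of $f$ thus have total first variation at most
$\Gamma\sum_ir_i^{-2}t_i^2<\infty$. The partial sums converge uniformly to $f$,
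and their gradients converge almost everywhere. So their graphs converge to $V$
as varifolds, and $\|\delta V\|(\R^3)<\infty$.

Let $X$ be the part of $[0,1]^2$ outside the discs $\B(a,2t_i)$ of all
generations. Then $\LM^2(X)\ge1-\pi/12>0$ and $f|X=0$. For almost all $x\in X$,
the tangent plane at $c=(x,0)$ is therefore horizontal. For each $i$, some disc
of generation $i$ lies in $\B(x,r_i)$. It is retained, because all discs of
earlier generations have distance greater than $r_i$ from $x$. The graph over
this disc lies in $\B(c,2r_i)$, and $|\tau-\tau(c)|\ge|Df|$ there. By
\eqref{eq:bump},
\[
  \textstyle\int_{\B(c,2r_i)}|\tau-\tau(c)|^2\ud\|V\|
  \ge\eta^2t_i^4\log(1/t_i)\ge2^{-12}\eta^2\omega(2r_i)r_i^4\log(1/r_i).
  \qedhere
\]
\end{proof}

\end{document}
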